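# Stochastic quantization of the Yukawa₂ model without cut-offs

Claude

*Autonomous unpublished manuscript*

**Abstract**

We remove the ultraviolet cut-off from the Grassmann Langevin equation proposed by Albeverio, Borasi, De Vecchi and Gubinelli for the Euclidean Yukawa model in two dimensions. On a torus, for every value of the coupling, the renormalized solutions converge globally in time as operators on the Fock space of the noise, and the Yukawa functional is invariant for the limit. At weak coupling we also take the infinite volume and long time limits. This gives a stationary, non-Gaussian solution on the plane whose equal-time moments are the Schwinger functions of the model. The proof writes Hilbert space norms of the solution as fermionic integrals in space-time and compares their renormalization group flow with an explicit mean-field flow.

## Table of contents

1. Introduction
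2. Effective potentials for causal Grassmann fields
3. The Yukawa₂ model
4. Approximation of the renormalization group flow
5. Removal of the cut-offs

## 1 Introduction

Stochastic quantization [16] describes a Euclidean field theory as the equilibrium of a Langevin equation in an auxiliary time. For fermions the fields anticommute, and so must the noise. Albeverio, Borasi, De Vecchi and Gubinelli [2] gave a meaning to such equations by realizing the noise through bounded operators on a Fock space, following Osterwalder and Schrader [15]. Their main result [2, Theorem 60] concerns the Yukawa₂ model with the boson integrated out and with an ultraviolet (UV) cut-off $\varepsilon$. It constructs a stationary solution, identifies its law and removes the space cut-off, for couplings below a threshold depending on $\varepsilon$. The removal of the UV cut-off is posed there as an open problem.

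There are two obstacles. First, renormalized products of fermion fields are unbounded operators, so a fixed point argument in operator norm is no longer available. Second, once the boson is integrated out, the interaction is critical for the usual power counting.

In this paper we remove the cut-off, using only Wick ordering and the second order counterterm for the boson mass. The result is Theorem 6. On a torus we obtain global solutions and invariance of the Yukawa functional for *every* coupling. For small coupling, with a threshold independent of all cut-offs, we obtain a stationary solution on $\mathbb R\times\mathbb R^2$ with the law of the Yukawa₂ model. The solutions are strong, in the sense that they are operators on the Fock space of the given noise.

To deal with the first obstacle, we estimate the vectors $P(\Psi)\Omega$, where $P$ is a polynomial and $\Omega$ is the vacuum. Their scalar products are correlation functions of two copies of the equation. After introducing a response field, these become purely fermionic integrals.

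To deal with the second, we sum explicitly the graphs in which no boson line lies on a cycle. The fermion bubble in these graphs is, up to a bounded error, the jump measure of a Lévy process. This keeps the dressed boson line small at all scales. At scale $\mu$ the resulting potential solves the flow equation up to an error $\mu^{-3/2}$, while causality limits the amplification of errors to essentially one power of $\mu$.

We do not treat the long time and infinite volume limits at strong coupling. Our initial data are the free field, possibly weighted by the interaction, and solutions are defined as limits of regularized solutions.

**Structure of the paper.** Section 2 contains general estimates for fermionic Gaussian integrals. Section 3 introduces the model, states Theorem 6 and derives the response field representation. Section 4 controls the flow. Section 5 completes the proof and closes with the analysis of the dressed boson line.

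### 1.1 Relations with previous works

**Singular Grassmann SPDEs.** The closest results are the following.

a) Chandra, Hairer and Peev [4] solve a mildly regularized Higgs–Yukawa₂ system locally in time, in a locally $C^*$-algebra. In [5] they reach the unregularized system by noncommutative regularity structures, again locally in time. Their boson is dynamical and self-interacting, so their equation differs from the one studied here.

b) De Vecchi, Fresta, Gordina and Gubinelli [7] construct weak solutions of a Wick renormalized cubic equation on the torus, in a narrow range of mild singularities. They point out that this does not answer the problem raised in [2].

We are not aware of earlier global strong solutions, or of an invariant state, for a singular Yukawa₂ Langevin equation.

**The static model.** The existence of the continuum Yukawa₂ theory is classical [19, 13, 6]. Lesniewski [12] constructed its effective action by a purely fermionic renormalization group, a method also used for the Gross–Neveu model [10]. De Vecchi, Fresta and Gubinelli [8] quantize subcritical fermionic theories through a forward-backward equation in the scale parameter, and leave Yukawa₂ open because it is critical in their setting. Duch [9] treats the Gross–Neveu model with the Polchinski equation. These works do not concern the Langevin dynamics.

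**Tools.** The response field is that of Martin, Siggia and Rose [14]. We use the tree formula of [3, 1] as in [18], and the bound of Pedra and Salmhofer [17] for time-ordered covariances. The idea of solving the flow equation only approximately is taken from [8]. Our approximation is the leading order of the large-$N$ expansion [11].

## 2 Effective potentials for causal Grassmann fields

### 2.1 Functionals and norms

Let $\mathbb T_R^2=\mathbb R^2/(2\pi R\mathbb Z)^2$ with $R\geq1$. Let $E=\mathbb R\times\mathbb T_R^2\times\mathcal J$, where $\mathcal J$ is a finite set of labels, and let $\mathrm de$ be Lebesgue measure times counting measure. Each label is of type $\psi$ or of type $\chi$. The *dimension* $d(e)$ is $1/2$ in the first case and $5/2$ in the second.

A *functional* is a series in anticommuting symbols $\Phi(e)$,
$$W=\sum_{n\text{ even}}\int W_n(\mathrm de_1,\dots,\mathrm de_n)\,\Phi(e_1)\cdots\Phi(e_n),$$
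whose kernels are antisymmetric complex Borel measures. We call $W$ *causal* if $W_0=0$ and each $W_n$ is carried by the configurations whose largest time is attained at an argument of type $\chi$.

For $\mu\geq1$, let $|W_n|_\mu$ be the least constant such that every one-point marginal of $\mu^{\sum_i d(e_i)}|W_n|$ is at most $|W_n|_\mu\,\mu^4\mathrm de$. Antisymmetrization does not increase this quantity. We denote by $\mathcal W_{\mu,\kappa}$ the Banach space of causal functionals with norm
$$\|W\|_{\mu,\kappa}=\sum_n\kappa^n|W_n|_\mu .$$
A causal kernel of degree $n\geq 2$ has total dimension at least $n/2+2$. For $\ell\geq16$ we have $\ell^{2-n/2}4^n\leq16\ell$, and therefore
$$\|W\|_{\mu/\ell,4\kappa}\leq16\,\ell\,\|W\|_{\mu,\kappa}. \tag{1}$$

A *covariance* is a bounded antisymmetric Borel kernel $C(e,e')$. It is *causal* if, for $e'$ of type $\chi$, it vanishes unless $e$ is of type $\psi$ and $t>t'$. We write $\mathbb E_C=e^{\Delta_C}$ for the Gaussian convolution, which contracts some of the arguments in pairs by Wick's rule. We set
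$$\mathcal R_C(W)=\log\mathbb E_Ce^W=\sum_{n\geq1}\mathcal R^n_C(W,\dots,W),$$
where $n!\,\mathcal R_C^n$ is the sum of the connected contractions of $n$ functionals.

A causal covariance preserves causality. Indeed, in any term one of the latest arguments is of type $\chi$, and it cannot be contracted.

**Definition 1.** *A covariance has constants $(\gamma,\alpha)$ at scale $\mu$ if, for all points $e_i$ and all unit vectors $y_i$ of a real Hilbert space,*
$$\big|\operatorname{Pf}\big(\langle y_i,y_j\rangle C(e_i,e_j)\big)\big|\leq\prod_i\gamma\mu^{d(e_i)},\qquad \sup_e\int\mu^{4-d(e)-d(e')}|C(e,e')|\,\mathrm de'\leq\alpha. \tag{2}$$

### 2.2 Gaussian integration

**Lemma 2.** *Let $C$ be causal, with constants $(\gamma,\alpha)$ at scale $\mu$. Then $\|\mathbb E_CW\|_{\mu,\kappa}\leq\|W\|_{\mu,\kappa+\gamma}$. Moreover $\mathcal R_C$ is analytic from the ball of radius $\gamma^2/(2\alpha)$ in $\mathcal W_{\mu,\kappa+3\gamma}$ to $\mathcal W_{\mu,\kappa}$. On this ball its derivative satisfies*
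$$\|\mathcal R_C'(W)\|\leq2,\qquad\|\mathcal R_C'(W)-\mathbb E_C\|\leq2\alpha\gamma^{-2}\|W\|_{\mu,\kappa+3\gamma}.$$

**Proof.** The first bound follows from (2). For $n\geq2$, the tree formula [3, 1] states that
$$n!\,\mathcal R^n_C(W^1,\dots,W^n)=\sum_{\mathcal T}\int \mathrm dP_{\mathcal T}(w)\,e^{\frac12\sum_{i,j}w_{ij}\Delta_{ij}}\prod_{\{i,j\}\in\mathcal T}\Delta_{ij}\prod_iW^i .$$
Here $\mathcal T$ runs over the trees on $\{1,\dots,n\}$, and $\Delta_{ij}$ contracts an argument of $W^i$ with one of $W^j$. Each $P_{\mathcal T}$ is a probability measure on positive semidefinite matrices with unit diagonal.

Fix one external argument and integrate along the tree, starting from its leaves. Each tree line costs $\alpha$. Every other argument costs $\kappa$ if it is external and $\gamma$ if it enters the Pfaffian. There are $(n-2)!/\prod_i(q_i-1)!$ trees with degrees $q_i$, and $\sum_i q_i=2n-2$. For a kernel of degree $k$,
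$$\sum_{q\geq1}\frac{k!}{(k-q)!\,(q-1)!}\gamma^q(\kappa+\gamma)^{k-q}=k\gamma(\kappa+2\gamma)^{k-1}\leq(\kappa+3\gamma)^k .$$
Hence
$$\|\mathcal R^n_C(W^1,\dots,W^n)\|_{\mu,\kappa}\leq\frac{(\alpha\gamma^{-2})^{n-1}}{n(n-1)}\prod_i\|W^i\|_{\mu,\kappa+3\gamma}.$$
Summing over $n$ gives the claims. □

Let $L=m_f^2-\Delta$, with $m_f>0$. We consider causal covariances whose $\psi\psi$ and $\psi\chi$ entries are, respectively, the kernels of
$$s(k)\,e^{-|t-t'|L}\qquad\text{and}\qquad 1_{t>t'}\,r(k)\,e^{-(t-t')L}, \tag{3}$$
with matrix-valued Fourier multipliers $s$ and $r$. Note that
$$e^{-|t-t'|L}=\int_{-\infty}^{t\wedge t'}2L\,e^{-(t-\tau)L}e^{-(t'-\tau)L}\,\mathrm d\tau . \tag{4}$$
We denote by $C^+$ the covariance obtained by restricting (4) to $\tau\geq0$ in the $\psi\psi$ entries and multiplying the $\psi\chi$ entries by $1_{t'\geq0}$.

**Lemma 3.** *Suppose that $s$ and $r$ vanish for $|k|>2\mu$, and that $|s|\leq A\langle k\rangle^{-1}$ and $|r|\leq A\langle k\rangle$. Then $C$ and $C^+$ satisfy the first bound in (2) with $\gamma=\mathrm{const}\cdot\sqrt A$, uniformly in $\mu,R\geq1$.*

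**Proof.** The constants $\gamma$ add when covariances are added, so we treat the two kinds of entries separately.

By (4) and Fourier expansion, the $\psi\psi$ entries have the form $\langle\xi_e,\zeta_{e'}\rangle$, with vectors of norm $O(\sqrt A\mu^{1/2})$. The Pfaffian is the vacuum expectation of the product of the Fock operators $a(\xi_{e_i}\otimes y_i)+a^*(\zeta_{e_i}\otimes y_i)$. It is therefore at most $\prod_i(\|\xi_{e_i}\|+\|\zeta_{e_i}\|)$.

Likewise the $\psi\chi$ entries have the form $1_{t>t'}\langle\xi_e,\zeta_{e'}\rangle$. We take $\xi=0$ on labels of type $\chi$ and $\zeta=0$ on labels of type $\psi$. The product of the two norms is $O(A\mu^3)$, so we may arrange that they are $O(\sqrt A\mu^{1/2})$ and $O(\sqrt A\mu^{5/2})$. Following [17], order the points by decreasing time, with type $\chi$ first in case of a tie. Up to a sign, the Pfaffian is again the vacuum expectation of the same product.

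Passing to $C^+$ does not increase the norms of the vectors. □

In a bounded region no smallness is needed. Let $\phi=\sum_{i=1}^n\eta_i\phi_i$, where the $\eta_i$ are Grassmann generators and $\phi_i\in L^1\cap L^\infty(E)$.

**Lemma 4.** *Suppose that $C$ vanishes outside $E'\times E'$, where $E'$ has finite measure, and satisfies the first bound in (2). Then the coefficients of $(\mathbb E_Ce^W)(\phi)$ are entire functions of $W\in\mathcal W_{\mu,2\gamma}$ and of the $\phi_i$. They are bounded on bounded sets, with bounds depending only on $\mu,\gamma,n$ and the measure of $E'$.*

**Proof.** Expand $W(\Phi+\phi)$, with $\Phi$ restricted to $E'$. At most $n$ arguments are evaluated on $\phi$. Every term has an argument lying in $E'$ or integrated against some $\phi_i\in L^1$. Its kernel therefore has finite total variation.

Give each argument $\Phi(e)$ the weight $\gamma\mu^{d(e)}$, and sum the weighted total variations over all degrees and all monomials in $\eta$. The resulting norm of $W(\Phi+\phi)$ is at most a constant times $\|W\|_{\mu,2\gamma}$. This norm is submultiplicative, and by (2) it dominates the Gaussian expectation. So the exponential series converges. □

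## 3 The Yukawa₂ model

### 3.1 Definition of the model

Fix masses $m_f,m_b>0$, and let $\gamma_1,\gamma_2$ be the first two Pauli matrices. The field has four components, two for the spinor and two for its conjugate. Put
$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\Gamma_j=\begin{pmatrix}0&\gamma_j\\\gamma_j^{\mathrm T}&0\end{pmatrix},\qquad D=m_fJ+\Gamma_1\partial_1+\Gamma_2\partial_2 .$$
The operator $D$, called $C_f$ in [2], is antisymmetric for the bilinear pairing and satisfies $D^*D=L$.

Let $\mathcal H$ be the antisymmetric Fock space over $L^2(\mathbb R\times\mathbb R^2;\mathbb C^4)$, with vacuum $\Omega$ and state $\omega=\langle\Omega,\cdot\,\Omega\rangle$. We identify $\mathbb T_R^2$ with $(-\pi R,\pi R]^2$, so that its Fock space $\mathcal H_R$ is a subspace of $\mathcal H$. On the torus, test functions $f\in\mathcal S(\mathbb R^2;\mathbb C^4)$ are periodized. On the torus or on the plane, the free Ornstein–Uhlenbeck field is
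$$X_t(f)=a(\overline{v_{t,f}})+a^*(L^{-1/2}D\,v_{t,f}),\qquad v_{t,f}(\tau)=\sqrt2\,1_{\tau<t}\,e^{-(t-\tau)L}L^{1/4}f . \tag{5}$$
These operators are bounded and anticommute. By (4), their covariance is $L^{-1}De^{-|t-t'|L}$. Since $L^{-1/2}D$ is unitary, the mixed covariances of $X$ and $X^*$, in either order, equal $L^{-1/2}e^{-|t-t'|L}$.

Let $\mathfrak a:\mathbb R^2\to[0,1]$ be smooth and radial, equal to $1$ for $|k|\leq1$ and to $0$ for $|k|\geq2$. Define the Fourier multipliers $\mathfrak a_\varepsilon=\mathfrak a(\varepsilon k)$ and $\Theta_\varepsilon=\mathfrak a_\varepsilon^2$, and let $X^\varepsilon=\mathfrak a_\varepsilon X$. The Wick ordered density is
$$\rho(\psi)=\tfrac12\psi\cdot J\psi-c_\varepsilon,\qquad c_\varepsilon=\omega\big(\tfrac12X^\varepsilon\cdot JX^\varepsilon\big)\in\mathbb R,$$
and the mass counterterm is
$$\sigma_\varepsilon=2\int\Theta_\varepsilon(k)^2\frac{|k|^2-m_f^2}{(|k|^2+m_f^2)^2}\frac{\mathrm dk}{(2\pi)^2}=\frac1\pi\log\frac1\varepsilon+O(1).$$
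We always take $\varepsilon<1$ so small that $\sigma_\varepsilon\geq0$.

Let $\lambda$ be the Yukawa coupling and $g=\lambda^2$. Integrating $e^{\lambda\int\varphi\rho}$ over a Gaussian boson $\varphi$ of squared mass $m_b^2+g\sigma_\varepsilon$ gives $e^{\mathcal V}$, where
$$\mathcal V(\psi)=\frac12\int_{\mathbb T_R^2}\rho(\psi)\,U\rho(\psi)\,\mathrm dx,\qquad U=g\,(m_b^2+g\sigma_\varepsilon-\Delta)^{-1}.$$

**Definition 5.** *Whenever the denominator is nonzero, the regularized Schwinger functions are*
$$\mathcal S^{\varepsilon,R}(f_1,\dots,f_n)=\frac{\omega\big(X_0^\varepsilon(f_1)\cdots X_0^\varepsilon(f_n)\,e^{\mathcal V(X_0^\varepsilon)}\big)}{\omega\big(e^{\mathcal V(X_0^\varepsilon)}\big)}.$$

### 3.2 Stochastic quantization

The Langevin equation on $\mathbb T_R^2$, started from the free field at time $-T\leq0$, is
$$\Psi_t=X_t^\varepsilon+\int_{-\infty}^t1_{s\geq-T}\,e^{-(t-s)L}\,\Theta_\varepsilon D\,F(\Psi_s)\,\mathrm ds,\qquad F(\psi)=\big(U\rho(\psi)\big)J\psi . \tag{6}$$
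Up to normalization, this is equation (70) of [2] with the counterterms inserted. Our mollifier is compactly supported in Fourier space, and the torus replaces the space cut-off.

By Lemma 8 below, (6) has a unique global solution $\Psi^{\varepsilon,R,T}$ made of bounded operators. For a polynomial $P$ in finitely many symbols $\Psi_t(f)$ and $X_t(f)$, we write $P^{\varepsilon,R,T}$ for the corresponding operator.

**Theorem 6.** *Let $m_f,m_b>0$.*

*a) For all $g\geq0$, $R\geq1$, $T\geq0$ and every $P$, the vectors $P^{\varepsilon,R,T}\Omega$ and $(P^{\varepsilon,R,T})^*\Omega$ converge in norm as $\varepsilon\to0$.*

*b) For all $g\geq0$ and $R\geq1$ there are constants $Z_\varepsilon\neq0$ such that*
$$\tilde\omega(P)=\lim_{\varepsilon\to0}Z_\varepsilon^{-1}\,\omega\big(P^{\varepsilon,R,0}\,e^{\mathcal V(X_0^\varepsilon)}\big)$$
*exists for every polynomial $P$ in the $\Psi_t(f)$ with $t\geq0$. The functional $\tilde\omega$ is nonzero and invariant under forward time translations. Moreover $\tilde\omega(1)\neq0$, except possibly for a discrete set of values of $g$.*

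*c) There is $g_0>0$ such that, for $0\leq g<g_0$, the vectors in a) converge as $\varepsilon\to0$, $R\to\infty$ and $T\to\infty$ jointly. The limiting moments are invariant under translations of space and time. The functions $\mathcal S^{\varepsilon,R}$ are well defined, and for every $t$*
$$\lim_{\varepsilon\to0,\ R,T\to\infty}\omega\big(\Psi^{\varepsilon,R,T}_t(f_1)\cdots\Psi^{\varepsilon,R,T}_t(f_n)\big)=\lim_{\varepsilon\to0,\ R\to\infty}\mathcal S^{\varepsilon,R}(f_1,\dots,f_n). \tag{7}$$
*For $0<g<g_0$ this law is not Gaussian.*

The proof occupies the rest of the paper. Lemma 9 writes the relevant scalar products as fermionic integrals. Proposition 13 integrates out the frequencies above a fixed scale. Section 5 treats the remaining frequencies in each of the three cases. We first explain how the theorem produces a solution.

**Corollary 7.** *In case a), resp. c), the limits of the vectors $P^{\varepsilon,R,T}\Omega$ form a dense subspace $\mathcal D$ of $\mathcal H_R$, resp. $\mathcal H$. The formula*
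$$\Psi_t(f)\,\lim P^{\varepsilon,R,T}\Omega:=\lim\Psi_t^{\varepsilon,R,T}(f)\,P^{\varepsilon,R,T}\Omega$$
*defines closable operators on $\mathcal D$. They preserve $\mathcal D$ and anticommute with each other and with $X$. The drift $\Theta_\varepsilon DF(\Psi^{\varepsilon,R,T})$, tested in space and after the initial time, converges in the same sense to $(\partial_t+L)(\Psi-X)$.*

**Proof.** The vectors $v_{t,f}$ are total in the one-particle space. Hence both $Q\Omega$ and $Q^*\Omega$ range over dense sets as $Q$ ranges over the polynomials in $X$.

With the cut-offs present, we have
$$\langle Q^*\Omega,\Psi_t(f)P\Omega\rangle=\langle(Q\Psi_t(f))^*\Omega,P\Omega\rangle,$$
and all four vectors converge. So the limiting operator is well defined and has a densely defined adjoint. The algebraic relations pass to the limit.

The last claim follows from (6) by dominated convergence, since the bounds in Section 5 are locally uniform in $t$. □

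At fixed $\varepsilon$ and $R$, equation (6) involves finitely many Fourier modes. In the next lemma $g$ ranges over a connected complex neighbourhood $\mathcal O$ of $0$ on which $U$ is analytic. The multiplier $\Theta_\varepsilon$ may be replaced by any even $\Theta\geq0$ with finite support, the noise being then $\sqrt\Theta X$.

**Lemma 8.** *Equation (6) has a unique global solution, which is analytic in $g$. Its moments at times $t\geq t_0\geq-T$ are linear functions of its law at time $t_0$, and these functions depend only on the differences $t-t_0$. The functional $G\mapsto\omega(G(X^\varepsilon_0)e^{\mathcal V(X_0^\varepsilon)})$ is invariant.*

*If the law of $\Psi_0$ converges as $T\to\infty$, locally uniformly on $\mathcal O$, then $\omega(e^{\mathcal V(X^\varepsilon_0)})\neq0$ and the limit is the normalization of this functional.*

**Proof.** Local existence follows by Picard iteration. The finitely many components of $\Psi-X^\varepsilon$ anticommute, so they generate finitely many monomials. As in [2, Theorem 31], these monomials solve a linear system whose coefficients are polynomials in $X^\varepsilon$ and affine in $U$. This gives global existence and analyticity.

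Use a real orthonormal basis of the modes, left derivatives $\partial_i$, and $K=\Theta L^{-1}D$. Since $F=\partial\mathcal V$, the generator is
$$\mathcal LG=\sum_i(-L\psi+LK\partial\mathcal V)_i\,\partial_iG+\sum_{i,j}(LK)_{ij}\,\partial_j\partial_iG .$$
The Itô formula [2, Theorem 32] states that $\partial_t\,\omega(G(\Psi_t)H)=\omega((\mathcal LG)(\Psi_t)H)$ for polynomials $H$ in the initial value. Its proof applies equally to complex coefficients and to polynomials $H$ in earlier values of $\Psi$. This gives the statement on moments.

Write $\langle G\rangle=\omega(Ge^{\mathcal V})$. Gaussian integration by parts reads
$$\langle\psi_iG\rangle=\sum_jK_{ij}\langle\partial_jG+(\partial_j\mathcal V)G\rangle ,$$
and implies $\langle\mathcal LG\rangle=0$.

A limit law $\varrho$ also satisfies $\varrho\circ\mathcal L=0$. At $g=0$ the operator $\mathcal L$ is triangular with respect to the degree, and $0$ is a simple eigenvalue. Its kernel therefore has dimension at most one for small $g$, whence $\langle1\rangle\varrho(G)=\langle G\rangle$. By analyticity this identity holds on all of $\mathcal O$. Taking $G=e^{-\mathcal V}$ shows that $\langle1\rangle\neq0$. □

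### 3.3 The response field

Taking adjoints in (6) shows that $\Psi^\dagger(g):=i\Psi(\bar g)^*$ solves the same equation, with $X^\dagger=iX^*$ in place of $X$ and the complex conjugate $\bar D$ in place of $D$.

For $\iota=1,2$, choose a cut-off $\varepsilon_\iota$ and a coupling $g_\iota$, and let $\Psi^{(\iota)}$ be either $\Psi$ or $\Psi^\dagger$. Let $X^{(\iota)}$ be the corresponding field $X$ or $X^\dagger$. The two copies share $R$, $T$ and the Fock space. We shall compute
$$\omega\big(P_1(\Psi^{(1)},X^{(1)})\,P_2(\Psi^{(2)},X^{(2)})\big) \tag{8}$$
for monomials $P_1$ and $P_2$.

We take $\Phi=(\psi^{(\iota)},\chi^{(\iota)})_{\iota=1,2}$ in Section 2, with the following causal covariance $C$.

- For $\iota\leq\iota'$, the $\psi^{(\iota)}\psi^{(\iota')}$ entries are the two-point functions under $\omega$ of $\mathfrak a_{\varepsilon_\iota}X^{(\iota)}$ and $\mathfrak a_{\varepsilon_{\iota'}}X^{(\iota')}$, in this order. Within one copy we call this kernel $S$.
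- The $\psi^{(\iota)}\chi^{(\iota)}$ entries are given by the kernel $\mathcal I$ of $1_{t>0}\Theta_{\varepsilon_\iota}De^{-tL}$, with $\bar D$ for a copy of $\Psi^\dagger$.
- The other entries are determined by antisymmetry or vanish.

Thus $C$ has the form (3), where $s$ and $r$ are symbols of order $-1$ and $1$, uniformly in the cut-offs.

Let $\Lambda=[-T,T_1]$, where $T_1\geq 0$ exceeds all the times in (8). Put $\hat\rho=\chi\cdot J\psi$ and
$$V=\sum_{\iota=1,2}\int_{\Lambda\times\mathbb T_R^2}\hat\rho^{(\iota)}\;U^{(\iota)}\rho(\psi^{(\iota)})\,\mathrm dt\,\mathrm dx .$$
Let $Y_1,\dots,Y_n$ be the factors of $P_1P_2$, with $\Psi$ replaced by $\psi$. Factors $X^{(\iota)}_t(f)$ are treated as further Gaussian variables, correlated with $\psi$ by the same rule and uncorrelated with $\chi$. Write $\mathbb E$ for the resulting Gaussian expectation.

**Lemma 9.** *Up to a fixed sign, the Taylor series of (8) at $g_1=g_2=0$ is the coefficient of $\eta_1\cdots\eta_n$ in the formal series*
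$$\mathbb E\big[e^{\sum_i\eta_iY_i}\big]\,(\mathbb E_Ce^V)(\phi),\qquad\phi(e)=\mathbb E\Big[\Phi(e)\sum_i\eta_iY_i\Big]. \tag{10a}$$

**Proof.** By Wick's rule, this series equals $\mathbb E[e^{\sum_i\eta_iY_i+V}]$. In $\mathbb E[Y_1\cdots Y_ne^V]$, contract first the field $\chi$ of each vertex. It must meet a field $\psi$ of the same copy at a strictly later time. Since the vertex $\chi\cdot F(\psi)$ is even, the contraction replaces that field by $\mathcal I*(1_\Lambda F(\psi))$, with no sign.

Times increase strictly along these contractions, so they form a forest attached to the $Y_i$. Each forest with $m$ vertices arises from $m!$ labellings, which cancels the factor $1/m!$ in $e^V$. We obtain exactly the Picard expansion of (6), with $\psi$ in place of the free field. The remaining contractions reproduce Wick's rule for $\omega$, because the first copy stands to the left of the second in (8). □

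Write $\phi=\sum_i\eta_i\phi_i$. Each $\phi_i$ is the periodization of a function which is rapidly decreasing in space and exponentially decreasing in time. Consequently $\phi_i$ is bounded in $L^1\cap L^\infty$, and converges there as $\varepsilon_1,\varepsilon_2\to0$, uniformly in $R$. The first factor in the series of Lemma 9 is also bounded and converges uniformly.

## 4 Approximation of the renormalization group flow

From now on, implicit constants depend only on the masses and the cut-off functions, unless we say otherwise.

### 4.1 Scale decomposition

Let $\vartheta$ have the same properties as $\mathfrak a$, and put $\vartheta_\mu=\vartheta(k/\mu)$. Define
$$C_{<\mu}=\vartheta_\mu C,\qquad C_{>\mu}=(1-\vartheta_\mu)C,\qquad C_{\mu,\nu}=(\vartheta_\nu-\vartheta_\mu)C,\qquad\dot C_\mu=\mu\partial_\mu C_{<\mu}.$$
We also use the dyadic slices $C_1=C_{<1}$ and $C_\nu=C_{\nu/2,\nu}$, for $\nu=2,4,\dots$. Integration by parts in $k$, followed by periodization, gives
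$$|C_\nu(e,e')|\lesssim\nu^{d(e)+d(e')}\,e^{-c\nu^2|t-t'|}\,(1+\nu|x-x'|)^{-6} \tag{9}$$
for some $c>0$. The same bound holds for $\dot C_\nu$, for all real $\nu\geq1$, and for the slices of $C_{>\mu}$. In particular, a slice has $L^1$ norm $O(\nu^{d+d'-4})$, where $d+d'-4\leq-1$.

Fix $\ell=2^{20}$. By Lemma 3 there is a fixed $\gamma$ such that the Pfaffian bound holds at scale $\mu$ for $C_{<\mu}$, for $C^+_{<\mu}$, and for $C_{\mu/\ell,\nu}$ with $1\leq\mu/\ell\leq\nu\leq\mu$. By (9), the last covariance also has a fixed constant $\alpha$.

Write $\|\cdot\|_\mu=\|\cdot\|_{\mu,4\gamma}$. Lemma 2 and (1) give $r_0>0$ such that
$$\big\|\mathcal R'_{C_{\mu/\ell,\nu}}(W)\,W'\big\|_{\mu/\ell}\leq32\,\ell\,\|W'\|_\mu=\ell^{5/4}\|W'\|_\mu\qquad\text{if }\|W\|_\mu\leq r_0. \tag{10}$$

### 4.2 The mean-field potential

A vertex of $V$ consists of two *half-vertices*, $\hat\rho$ and $\rho$, joined by a boson line $U$. Each half-vertex has two legs, except for the term $-c_\varepsilon$ of $\rho$, which has none. The term of order $n$ in $\mathcal R_{C_{>\mu}}(V)$ is $1/n!$ times a sum over connected graphs with $n$ labelled vertices.

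The fermion lines of a graph group its half-vertices into *blocks*. A block is an open chain with two external legs, a closed loop, or an isolated constant. We call the graph a *cactus* if its blocks, joined by the boson lines, form a tree. It then has $n+1$ blocks.

Let $M_\mu$ be the formal sum of the cacti. Let $H_\mu$ be the part of $\Delta_{\dot C_\mu}M_\mu$ in which the two contracted legs belong to different chains.

**Lemma 10.** *As formal power series in $g_1,g_2$, for $\mu<\mu'$,*
$$\mathcal R_{C_{\mu,\mu'}}(M_{\mu'})-M_\mu=\int_\mu^{\mu'}\mathcal R'_{C_{\mu,\nu}}(M_\nu)\,H_\nu\,\frac{\mathrm d\nu}\nu. \tag{11}$$

**Proof.** The operator $-\nu\partial_\nu$ replaces one fermion line of a cactus by $\dot C_\nu$. Cut this line. If it lay in a loop, we obtain a cactus in which the two new legs are the ends of one chain. If it lay in a chain, we obtain two cacti.

Conversely, closing one chain of a cactus, or joining two cacti by a line, always produces a cactus. So the only terms of $e^{-M_\nu}\Delta_{\dot C_\nu}e^{M_\nu}$ missing from $-\nu\partial_\nu M_\nu$ are those of $H_\nu$. In other words,
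$$(\nu\partial_\nu+\Delta_{\dot C_\nu})\,e^{M_\nu}=H_\nu\,e^{M_\nu}.$$
Now differentiate $\log\mathbb E_{C_{\mu,\nu}}e^{M_\nu}$ with respect to $\nu$ and integrate. □

A loop with exactly one $\rho$ and one $\hat\rho$ is called a *bubble*. It contains a line $\psi\chi$, so it involves only one copy. By the replacement rule in the proof of Lemma 9, its kernel is
$$\Pi_\mu(t,x)=\operatorname{tr}\big[\mathcal I_{>\mu}(t,x)\,J\,S_{>\mu}(t,-x)\,J^{\mathrm T}\big].$$
We regard $U$ as a measure on space-time carried by $t=0$, and sum the strings of bubbles:
$$U_\mu=U+U*\Pi_\mu*U+\cdots,\qquad\widehat{U_\mu}=\big(g^{-1}(m_b^2+|k|^2)+\sigma_\varepsilon-\widehat{\Pi_\mu}\big)^{-1}. \tag{12}$$
Strings are directed and open, so they carry no symmetry factors. Time is monotone along a string, so its intermediate times lie in $\Lambda$ whenever its two ends do. Therefore $M_\mu$ is the sum of the *reduced* cacti, those without bubbles, with boson lines $U_\mu$.

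Fix $g_*>0$ and $\mu_0=\ell^{j_0}$ with $j_0\geq0$, and put
$$u(g)=\big(|g|^{-1}+\log\mu_0\big)^{-1},\qquad\Sigma=\{0<|g|<g_*,\ |\arg g|<\pi/4\}.$$
We call $(g_*,\mu_0)$ *admissible* if $u(g_*)+g_*\mu_0^{-3/2}$ is below a sufficiently small fixed constant. Any $g_*$ is admissible with $\mu_0$ large, and $\mu_0=1$ is admissible with $g_*$ small.

We fix an admissible pair and assume that $\varepsilon_\iota<1/(2\mu_0)$. Let $\mathcal O$ be the union of $\Sigma$ and a small disc around $0$. The radius of this disc depends on the UV cut-offs, but not on $R$, $\Lambda$ or $\mu$.

**Lemma 11.** *For $\mu\geq\mu_0$, the series $U_\mu$ extends analytically to $g\in\mathcal O$ as a finite measure on $[0,\infty)\times\mathbb T_R^2$. The following statements hold uniformly in $R$.*

*i. The total variation satisfies $\|U_\mu\|\lesssim u(g)$.*

*ii. For Borel functions $h\geq0$, we have $\sup\,(|U_\mu|*h)\lesssim|g|\,\sup_t\|h(t,\cdot)\|_{L^{4/3}}$.*

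*iii. For fixed $\mu$ and $g\in\Sigma$, the measure $U_\mu$ converges in total variation as $\varepsilon\to0$.*

*iv. We have $\|(\Pi_1-\sigma_\varepsilon\delta)*h\|_{L^1}\lesssim\|h\|_{BV}$, where $\delta$ is the Dirac mass at the origin and the $BV$ norm includes the $L^1$ norm.*

The proof is given in Section 5.3. Below we write $|g|=\max(|g_1|,|g_2|)$ and $u=u(|g|)$.

**Lemma 12.** *Let $\mu_0\leq\nu\leq\mu\leq\ell\nu$. There is a constant $A$ such that the reduced cacti with $n$ vertices contribute at most $(Au)^n$ to $\|M_\nu\|_\mu$, and at most $A|g|\mu^{-3/2}(Au)^{n-1}$ to $\|H_\nu\|_\mu$.*

*In particular, $M_\nu$ and $H_\nu$ are analytic on $\mathcal O^2$, with*
$$\|M_\nu\|_\mu\lesssim u,\qquad\|H_\nu\|_\mu\lesssim|g|\,\mu^{-3/2}.$$
*For fixed $\nu$ and $g_\iota\in\Sigma$, the functional $M_\nu$ converges as $\varepsilon_1,\varepsilon_2\to0$, uniformly in $R$ and $\Lambda$.*

**Proof.** Every graph is causal, because $\hat\rho$ sits at the later end of its boson line. We drop the restriction to $\Lambda$ when taking absolute values. We claim that a block with $m$ half-vertices, whose contracted legs have total dimension $d$, costs at most
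$$A^m\nu^{\,d-4(m-1)}. \tag{13}$$
For a chain, this follows by bounding all its lines in $L^1$.

Consider a loop with $p$ half-vertices $\rho$ and $q$ half-vertices $\hat\rho$. If $p=0$, all its lines are strictly time-ordered and it vanishes. If $(p,q)=(1,0)$, we combine it with the constant $-c_\varepsilon$. What remains is a contraction with $-C_{<\nu}$, of size $O(\nu)$, in agreement with (13). The case $(p,q)=(1,1)$ has been removed.

In every other case, decompose the lines of the loop into slices. Bound a line of lowest scale $\nu'$ in $L^\infty$ and the others in $L^1$. Summing over the other scales gives $A^m(\nu')^{4-3p-q}$. The exponent is at most $-1$, so the sum over $\nu'\geq\nu/2$ gives (13).

The lines bounded in $L^1$, together with the boson lines, form a spanning tree. We integrate over its relative coordinates, with one external point fixed. Each vertex has dimension $4$, and $\sum(m-1)=n-1$ over the blocks. Hence the marginals of the graph are at most $(Au)^n\nu^{4-d_{\mathrm{ext}}}$, where $d_{\mathrm{ext}}$ is the dimension of the external legs. There are at most $2n+2$ such legs. The weights in $\|\cdot\|_\mu$ therefore only change $A$.

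To count the cacti, root the block tree and orient each block. A labelled cactus is determined by a rooted plane tree with $n$ edges, a labelling of these edges, and a bounded number of choices for each half-vertex. So there are at most $A^nn!$ cacti, including the choices of indices. This proves the bound for $M_\nu$.

A graph of $H_\nu$ has one additional line $\dot C_\nu$, chosen in $O(n^2)$ ways. It joins two different blocks, so it closes a cycle of the spanning tree containing a boson line. Integrate first over the relative coordinate of this boson line, keeping the other relative coordinates fixed. By (9),
$$\sup_t\|\dot C_\nu(t,\cdot)\|_{L^{4/3}}\lesssim\nu^{d+d'-3/2},$$
where $d$ and $d'$ are the dimensions of the contracted legs. By Lemma 11.ii, one factor $u$ is thus replaced by $|g|\nu^{-3/2}$.

Finally, each fixed slice, and the term left from $c_\varepsilon$, is independent of the UV cut-offs once they are small. The boson lines converge by Lemma 11.iii. All the sums above have majorants independent of the cut-offs, of $R$ and of $\Lambda$. Dominated convergence gives the last claim. □

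### 4.3 Comparison with the exact flow

**Proposition 13.** *The formal series $\mathcal R_{C_{>\mu_0}}(V)$ is the Taylor series of an analytic map $V_{\mu_0}:\mathcal O^2\to\mathcal W_{\mu_0,4\gamma}$, which satisfies*
$$\|V_{\mu_0}\|_{\mu_0}\lesssim u+|g|\mu_0^{-3/2}\lesssim|g|.$$
*For $g_\iota\in\Sigma$, it converges as $\varepsilon_1,\varepsilon_2\to0$, uniformly in $R$ and $\Lambda$.*

**Proof.** By (10) and Lemma 12, both sides of (11) are analytic on $\mathcal O^2$ when $\mu'=\ell\mu$ and $\mu\geq\mu_0$. Hence (11) holds there.

Let $\mu_j=\ell^j$. For $j$ large we have $C_{>\mu_j}=0$, and we put $V_{\mu_j}=V=M_{\mu_j}$. (Here $V_{\mu_{j_0}}$ is the functional $V_{\mu_0}$ of the statement, and the symbol $\mu_0$ keeps its meaning $\ell^{j_0}$.) Then define, downwards in $j>j_0$,
$$V_{\mu_j/\ell}=\mathcal R_{C_{\mu_j/\ell,\mu_j}}(V_{\mu_j}).$$
Let $e_j=\|V_{\ell^j}-M_{\ell^j}\|_{\ell^j}$. As long as $V_{\ell^j}$ lies in the ball of radius $r_0$, equations (10) and (11) give
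$$e_{j-1}\leq\ell^{5/4}\big(e_j+A|g|\,\ell^{-3j/2}\big).$$
Since $5/4<3/2$, it follows that
$$e_j\lesssim|g|\,\ell^{-3j/2}. \tag{14}$$
By admissibility, $V_{\ell^j}$ stays in that ball for all $j\geq j_0$. This closes the induction and proves the analyticity and the bound.

Now consider two choices of UV cut-offs, distinguishing the second by a tilde, and fix $j>j_0$. Once all the cut-offs are small enough, the maps which lead from scale $\ell^j$ down to scale $\mu_0$ do not depend on them. Therefore
$$\|V_{\mu_0}-\tilde V_{\mu_0}\|_{\mu_0}\leq\ell^{5(j-j_0)/4}\Big(\|M_{\ell^j}-\tilde M_{\ell^j}\|_{\ell^j}+A|g|\,\ell^{-3j/2}\Big).$$
Let first the cut-offs tend to zero, using Lemma 12, and then let $j\to\infty$. □

## 5 Removal of the cut-offs

By Lemma 9, the correlation function (8) has the same Taylor series as a coefficient of
$$\mathbb E\big[e^{\sum_i\eta_iY_i}\big]\,\big(\mathbb E_{C_{<\mu_0}}e^{V_{\mu_0}}\big)(\phi). \tag{15}$$
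In each case below, (15) is analytic on $\mathcal O^2$. By Lemma 8 so is (8), and the two agree on this connected set. The case $g=0$ of Theorem 6 is immediate.

### 5.1 Arbitrary coupling on the torus

**Proof of Theorem 6.a).** Choose an admissible pair with $g_*>g$. The kernels of $V_{\mu_0}$ are carried by $\Lambda\times\mathbb T_R^2\times\mathcal J$, which has finite measure. So we may restrict $C_{<\mu_0}$ to this set. Lemma 4 and Proposition 13 show that (15) is analytic, and that it converges as $\varepsilon_1,\varepsilon_2\to0$.

Taking $\Psi^{(1)}=\Psi^\dagger$ and $\Psi^{(2)}=\Psi$, we find that the scalar products
$$\langle P^{\varepsilon_1,R,T}\Omega,\,P^{\varepsilon_2,R,T}\Omega\rangle$$
have a limit as $\varepsilon_1,\varepsilon_2\to0$ jointly. Hence $P^{\varepsilon,R,T}\Omega$ is Cauchy. Exchanging the two copies gives the same conclusion for the adjoints. □

**Proof of Theorem 6.b).** We generate the interacting initial state by an auxiliary dynamics at negative times, in which the low frequencies are weakly coupled. Keep the same admissible pair. For $0<\beta\leq1/9$, put
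$$\Theta'=\Theta_\varepsilon\big(1-(1-\beta)\vartheta_{\mu_0}\big).$$
Let $\Psi'$ solve (6) with $\Theta_\varepsilon$ replaced by $\Theta'$ at negative times in the drift. In the noise, we correspondingly replace $\mathfrak a_\varepsilon$ by $\sqrt{\Theta'}$ for $\tau<0$ in (5). The constants $c_\varepsilon$ and $\sigma_\varepsilon$ are unchanged.

Only one copy is needed here. Lemma 9 holds with the same proof, and with covariance
$$C_{>\mu_0}+\beta\,C_{<\mu_0}+(1-\beta)\,C^+_{<\mu_0}.$$
The first term is integrated by Proposition 13. The second has constants $(\gamma/3,O_{\mu_0}(\beta))$ at scale $\mu_0$. For $\beta$ small, Lemma 2 integrates it and leaves an element of $\mathcal W_{\mu_0,3\gamma}$. The third acts only on $[0,T_1]\times\mathbb T_R^2$, so Lemma 4 applies.

Consequently the moments of $\Psi'$ are bounded on $\mathcal O$, uniformly in $T$ and $\varepsilon$. For $g\in\Sigma$ they converge as $\varepsilon\to0$, uniformly in $T$.

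Fix $\varepsilon$. Each Taylor coefficient of a moment is an absolutely convergent Picard integral, and converges as $T\to\infty$. By Vitali's theorem, the moments converge locally uniformly on $\mathcal O$. By Lemma 8, the law of $\Psi_0'$ tends to the normalized Gibbs functional with potential $\mathcal V$ and Gaussian covariance $K'=\Theta'L^{-1}D$.

The covariances $K'$ and $K=\Theta_\varepsilon L^{-1}D$ are invertible on the same set of modes. They differ only for $|k|<2\mu_0$, where $\Theta_\varepsilon=1$. Thus there is a quadratic polynomial $Q$ in finitely many modes, *independent of $\varepsilon$*, such that the Gaussian law with covariance $K'$ is the one with covariance $K$ weighted by $e^{-Q}$ and normalized. Put
$$Z_\varepsilon=\omega\big(e^{-Q(X_0^\varepsilon)}e^{\mathcal V(X_0^\varepsilon)}\big),$$
which is nonzero by Lemma 8.

For $t\geq0$ the process $\Psi'$ follows the original dynamics. Therefore
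$$Z_\varepsilon^{-1}\,\omega\big(P^{\varepsilon,R,0}e^{\mathcal V(X_0^\varepsilon)}\big)=\lim_{T\to\infty}\omega\big(P(\Psi')\,e^{Q(\Psi_0')}\big).$$
Since $e^Q$ is a fixed polynomial, the right-hand side converges as $\varepsilon\to0$. The left-hand side is invariant under forward time translations by Lemma 8. It equals $1$ for $P=e^{-Q(\Psi_0)}$, so $\tilde\omega\neq0$.

Finally, $\tilde\omega(1)$ is analytic on $\Sigma$. Since $\|V_{\mu_0}\|_{\mu_0}\lesssim|g|$, it tends to $1/\omega(e^{-Q})\neq0$ as $g\to0$. Its zeros in $[0,g_*)$ are therefore isolated. Different choices of $g_*,\mu_0,\beta$ give proportional nonzero functionals, and $g_*$ is arbitrary. □

### 5.2 The stationary solution on the plane

**Proof of Theorem 6.c).** Take $\mu_0=1$ and $g_*$ small. By (9), the covariance $C_{<1}$ has constants $(\gamma,O(1))$ at scale $1$. So Lemma 2 defines $W=\mathcal R_{C_{<1}}(V_1)$, and the last factor of (15) is $e^{W(\phi)}$.

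Only finitely many kernels of $W$ contribute to $W(\phi)$. Each is estimated by placing one $\phi_i$ in $L^1$ and the others in $L^\infty$. It follows that (8) is bounded on $\mathcal O^2$, uniformly in all the cut-offs. For $g_\iota\in\Sigma$ it converges as $\varepsilon_1,\varepsilon_2\to0$, uniformly in $R$ and $T$. As before, the vectors in a) are Cauchy in $\varepsilon$, now uniformly in $R$ and $T$.

Fix $\varepsilon$. The map $g\mapsto P^{\varepsilon,R,T}\Omega$ is analytic on $\mathcal O$. It is bounded uniformly in $R$ and $T$, as we see by taking $(g_1,g_2)=(\bar g,g)$.

Extend the fields periodically to $\mathbb R^2$. By (5), the operators $X_t^\varepsilon(x)$ are uniformly bounded and converge in norm as $R\to\infty$. The same holds for $X_t(f)$ and $c_\varepsilon$. Every Taylor coefficient of $\Psi_t(x)$ is a finite sum of integrals of products of these objects against integrable kernels. So it converges as $R,T\to\infty$, and also as $T\to\infty$ for fixed $R$.

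Vitali's theorem gives convergence of the vectors on $\mathcal O$. The adjoints are treated in the same way. Together with the uniformity in $\varepsilon\to0$, this proves the joint convergence.

The moments are invariant under space translations for each $R$, and a time translation only changes $T$. Hence the limit is invariant under both. Lemma 8 identifies the limit $T\to\infty$ at fixed $\varepsilon$ and $R$, and (7) follows.

It remains to show that the law is not Gaussian. Take $g>0$, and let $e_j'$ be the norm of the part of degree at least four of $V_{\ell^j}-M_{\ell^j}$. We use three facts:

- By Lemma 2, the derivative of each step of the flow is $\mathbb E_C+O(g)$.
- The map $\mathbb E_C$ does not raise the degree.
- The one-vertex graphs of $H_\nu$ have degree two.

With Lemma 12 and (14), these give $e'_{j-1}\leq\ell^{5/4}e_j'+O(g^2\ell^{-3j/2})$. Hence $e_0'=O(g^2)$. The quartic part of $W$ is therefore the one-vertex term with boson line $U_1$, up to $O(g^2)$.

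Let $G_b=(m_b^2-\Delta)^{-1}$. By (12),
$$U_1-gG_b=gG_b*U_1*(\Pi_1-\sigma_\varepsilon\delta).$$
The $\psi$ components of the $\phi_i$ are bounded in $W^{1,1}$, so the coefficients of $1_\Lambda\,\phi\cdot J\phi$, formed from these components, are bounded in $BV$. By Lemma 11.iv, replacing $U_1$ by $gG_b$ costs $O(g^2)$.

Thus the truncated four-point function equals its first order Taylor term plus $O(g^2)$, uniformly in $\varepsilon,R,T$. At equal times and for $T\to\infty$, this first order term can be read from Definition 5.

Choose a real $h\in\mathcal S(\mathbb R^2)$, $h\neq0$. Define $f_1,\dots,f_4$ by requiring that $L^{-1}Df_i$ be $h$ times the $i$-th basis vector of $\mathbb C^4$. The limiting truncated function is then
$$\pm\,g\int h^2\,G_b(h^2)\,\mathrm dx+O(g^2).$$
It is nonzero for $0<g<g_0$, provided $g_0\leq g_*$ is small enough. □

### 5.3 Some auxiliary results

**Proof of Lemma 11.** We work first on the plane, and write $\|\cdot\|$ for total variation.

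*The bubble.* Let $p$ and $q$ be the kernels of $\theta e^{-tL}$ and $\theta L^{-1}e^{-tL}$, where $\theta=(1-\vartheta_\mu)\Theta_\varepsilon$. We have $\operatorname{tr}(\Gamma_iJ\Gamma_jJ^{\mathrm T})=-4\delta_{ij}$ and $\operatorname{tr}J^2=-4$, and the cross terms have zero trace. Hence
$$\Pi_\mu=4\cdot1_{t>0}\,\big(\nabla p\cdot\nabla q-m_f^2\,pq\big).$$
This kernel is real, so it is the same for $\Psi^\dagger$.

Let $\Pi^\varepsilon$ and $\Pi^0$ be the same expression with $\theta=\Theta_\varepsilon$ and $\theta=1$, respectively. By Parseval's identity, $\int\Pi^\varepsilon=\sigma_\varepsilon$.

For $\theta=1$, both $p$ and $q=\int_t^\infty p\,\mathrm ds$ are radially decreasing, and $pq$ is integrable. So $\Pi^0$ differs by an integrable function from
$$\Pi^+:=4\cdot1_{t>0}\,\nabla p\cdot\nabla q\ \geq0 .$$
For $0<t\leq1$, Parseval's identity also gives
$$\frac1t\lesssim\int\Pi^+(t,x)\,\mathrm dx=\frac1{2\pi t}+O(1+|\log t|). \tag{16}$$

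Decompose the two lines of any of these bubbles into slices, of scales $\nu_-\leq\nu_+$. By (9), the corresponding term is at most a constant times
$$\frac{\nu_-}{\nu_+}\,\nu_+^4\,e^{-c\nu_+^2t}\,(1+\nu_+|x|)^{-6}. \tag{17}$$
Its mass is $O(\nu_-/\nu_+)$. Restricting it to $t<\tau$ gains a factor $\tau\nu_+^2$, and restricting it to $t>\tau$ gains $(\tau\nu_+^2)^{-1}$.

Put $\bar\mu=\min(\mu,1/\varepsilon)$ and
$$N=\Pi^+1_{\varepsilon^2<t<\bar\mu^{-2}},\qquad b=\int\Pi^+1_{\bar\mu^{-2}<t<1},\qquad B=\Pi_\mu-N+(b+\|N\|-\sigma_\varepsilon)\,\delta .$$
We claim that $\|B\|\lesssim1$. The coefficient of $\delta$ is bounded by (16). To compare $\Pi_\mu$ with $\Pi^01_{\varepsilon^2<t<\bar\mu^{-2}}$, we distinguish three classes of pairs.

- If $\nu_+>1/(2\varepsilon)$ or $\nu_+<4\bar\mu$, only boundedly many values of $\nu_+$ occur in $\Pi_\mu$. In the second kernel, the restriction in time makes the sum over $\nu_+$ converge.
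- The pairs with $\nu_-<4\bar\mu\leq\nu_+$ have bounded total mass.
- The remaining pairs give equal terms in $\Pi_\mu$ and $\Pi^0$. Their mass outside the time window is $O\big(\sum_{\nu_+}[(\varepsilon\nu_+)^2+(\bar\mu/\nu_+)^2]\big)=O(1)$.

This proves the claim.

On the torus, the bubble is the periodization of the planar bubble plus terms in which the two lines are displaced by $2\pi Rn$, with $n\in\mathbb Z^2\setminus\{0\}$. By (9), these extra terms have mass $O(\nu_-^{-5}/\nu_+)$ for each pair of slices, uniformly in $R$. This is summable, so the extra terms are bounded in $L^1$ and converge there as $\varepsilon\to0$, uniformly in $R$. We include them in $B$ and periodize all the other kernels.

*The bounds.* Let $\pi_s=\exp(s(N-\|N\|\delta))$, where the exponential is taken for convolution. Since $N\geq0$, this is a probability measure on $\{t\geq0\}$. Let $\mathsf h_z$ be the kernel of $e^{z\Delta}$, regarded as a measure carried by $t=0$. For $g\in\Sigma$, define
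$$U_+=\int_0^\infty e^{-s(m_b^2/g+b)}\,\mathsf h_{s/g}*\pi_s\,\mathrm ds .$$
For $|\arg z|<\pi/4$ we have $\|\mathsf h_z\|_{L^1}\leq\sqrt2$ and $\|\mathsf h_z\|_{L^4(\mathbb T_R^2)}\lesssim1+|z|^{-3/4}$. Moreover $b\gtrsim\log\mu_0$ by (16). So $U_+$ satisfies i, and by Hölder's inequality it satisfies ii.

Comparing Fourier transforms with (12), we obtain
$$U_\mu=U_+*\sum_{n\geq0}(B*U_+)^{*n}. \tag{18}$$
By admissibility $\|B*U_+\|\leq1/2$. Hence $U_\mu$ is analytic on $\Sigma$ and satisfies i and ii.

On a small disc around $0$, expand instead around $gG_b$, using $\|\Pi_\mu-\sigma_\varepsilon\delta\|\lesssim1+\log(1/\varepsilon)$. This gives the same bounds. The two definitions agree on the overlap, since they have the same Fourier transform.

*Convergence.* Fix $\mu$. On the plane, write
$$\Pi_\mu-\sigma_\varepsilon\delta=(\Pi_\mu-\Pi^\varepsilon)+\Big(\Pi^\varepsilon-\delta\int\Pi^\varepsilon\Big).$$
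The first term contains only pairs with $\nu_-<4\mu$, and their masses are summable. In the second term, by (17), each pair acts from $BV$ to $L^1$ with norm $O(\nu_-\nu_+^{-2})$, which is also summable. This proves iv.

Each pair is eventually independent of $\varepsilon$. So $(\Pi_\mu-\sigma_\varepsilon\delta)*h$ converges in $L^1$ for $h\in C_c^\infty$. The same is true of $(N-\|N\|\delta)*h$, because (17) gives
$$\int\min(1,t+|x|)\,\Pi^+<\infty. \tag{19}$$
Since $B$ is bounded, $B*h$ converges in $L^1$ for every $h\in L^1$.

We next show that $\pi_s=\pi_s^\varepsilon$ converges in total variation, for each $s>0$. Let $\varepsilon'<\varepsilon<\varepsilon_0$. Then $\pi^{\varepsilon'}_s$ is the convolution of $\pi_s^\varepsilon$ with a probability measure which, by (19), tends weakly to $\delta$ as $\varepsilon\to0$.

In turn, $\pi_s^\varepsilon$ is the convolution of $\pi_s^{\varepsilon_0}$ with a probability measure. The measure $\pi_s^{\varepsilon_0}$ is an integrable function plus an atom of mass $e^{-s\|N^{\varepsilon_0}\|}$. By the continuity of translations in $L^1$,
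$$\limsup_{\varepsilon,\varepsilon'\to0}\|\pi_s^\varepsilon-\pi_s^{\varepsilon'}\|\leq2e^{-s\|N^{\varepsilon_0}\|}.$$
The right-hand side tends to zero as $\varepsilon_0\to0$, by (16). So $\pi_s^\varepsilon$ converges in total variation to an integrable function, and by dominated convergence so does $U_+$.

It follows that $B*U_+$ converges in total variation. By (18), so does $U_\mu$. Periodization does not increase the norms, and the extra terms on the torus converge uniformly in $R$. This proves iii. □
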